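\documentclass{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Pol}{\operatorname{Pol}}

\begin{document}
\title{Operator algebras generated by Kazhdan groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which operator algebras are generated by a group of unitaries that has
property (T) as a discrete group. Up to passing to matrices, we characterize
them in terms of derivations. The main step is a unitary counterpart of the
theorem of Ershov and Jaikin-Zapirain: if a $\ast$-algebra $A$ over $\Q$ is
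generated by the entries of a unitary matrix, then some $M_n(A)$ is spanned by a
Kazhdan group of unitaries if and only if all derivations of $A$ into Hilbert
bimodules are approximately inner. This applies to the algebras of property (T)
quantum groups defined over $\Q$. We also show that property (T) alone is not
enough: there is a $II_1$ factor with property (T) such that no matrix algebra
over it is generated by a Kazhdan group.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

Property (T) began as a property of groups. It was carried over to $II_1$
factors by Connes and Jones \cite{CJ} and to $C^*$-algebras by Bekka
\cite{Bekka} (see also \cite{Brown}), with bimodules in place of unitary
representations and central vectors in place of invariant ones.

In one direction these notions are easy to compare. By a \emph{Kazhdan group} we
will always mean a discrete group with property (T). If a $II_1$ factor is
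generated by a Kazhdan group $\Gamma$ of unitaries, then $\Gamma$ acts by
conjugation on every bimodule, and so the factor has property (T). The trace need
not restrict to the regular character of $\Gamma$, and this makes the class very
large. Chifan, Drimbe and Ioana \cite{CDI} proved that every separable $II_1$
factor embeds into a factor of this kind. Results about property (T) factors,
such as the strong $1$-boundedness theorem of Hayes, Jekel and Kunnawalkam
Elayavalli \cite{HJK}, are often stated for both classes side by side.

However, property (T) also occurs where no group is in sight, for instance for
the quantum groups of Vaes and Valvekens \cite{VV}. So it is natural to ask about
the other direction. \emph{Is every property (T) factor generated by a Kazhdan
group? Which operator algebras are generated by such a group?}

If one does not insist on unitaries, there is nothing left to ask. Ershov and
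Jaikin-Zapirain \cite{EJ} proved that the elementary group $EL_n(R)$ is a Kazhdan
group for every finitely generated unital ring $R$ and every $n\geq3$, and this
group spans $M_n(R)$. For unitary groups no such statement can hold. A Kazhdan
group has only finitely many irreducible unitary representations in each finite
dimension, so it cannot span $M_n(\Q[\mathbb{Z}])$, whose representations move in
a circle. In general, a derivation of the ring gives a cocycle of the group, and
that cocycle has to be a coboundary.

Our main result says that derivations are the only obstruction. We call a unital
$\ast$-algebra over $\Q$ a \emph{$\ast$-ring}. We say that it is \emph{of unitary
type} if it is generated by the entries of one unitary matrix, and that it is
\emph{rigid} if each of its derivations into a Hilbert bimodule is a pointwise
limit of inner ones. Precise definitions are in section 1.

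\medskip

\noindent\textbf{Theorem \ref{main}.} \textit{Suppose $A$ is a $\ast$-ring of
unitary type. The following are equivalent:}

\begin{enumerate}
\item \textit{$A$ is rigid.}

\item \textit{For some $n$, $M_n(A)$ is the linear span of a Kazhdan group of
unitaries.}

\item \textit{Every derivation of $A$ into a Hilbert bimodule is inner.}
\end{enumerate}

\medskip

The group is explicit. It is generated by signed permutation matrices and by
finitely many reflections $1-2P\otimes p$, where $p$ is a projection in a matrix
ring over $A$ and $P$ is the projection onto a diagonal of a cube.

In section 5 we pass to completions and obtain the following characterization.

\medskip

\noindent\textbf{Theorem \ref{completion}.} \textit{Suppose $\MM$ is a unital
$C^*$-algebra or a von Neumann algebra. The following are equivalent:}

\begin{enumerate}
\item \textit{Some $M_n(\MM)$ is generated by a Kazhdan group of unitaries.}

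\item \textit{Some $M_k(\MM)$ is generated by a rigid $\ast$-subring of unitary
type.}
\end{enumerate}

\medskip

In particular, the quantum examples mentioned above do come from groups.

\medskip

\noindent\textbf{Corollary \ref{quantum}.} \textit{Suppose $\mathbb{G}$ is a
compact quantum group defined over $\Q$ whose dual has property (T). Then, for
some $n$, both $M_n(C(\mathbb{G}))$ and $M_n(L^\infty(\mathbb{G}))$ are generated
by a Kazhdan group of unitaries.}

\medskip

Peterson \cite{Peterson} characterized property (T) for a separable finite factor
by the innerness of all \emph{closable} derivations on a suitable countably
generated subalgebra. Condition (2) above has no closability in it, and it turns
out to be strictly stronger. The answer to the first question is negative.

\medskip

\noindent\textbf{Corollary \ref{negative}.} \textit{There is a separable $II_1$
factor $\MM$ with property (T) such that no $M_n(\MM)$ is generated by a Kazhdan
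group of unitaries.}

\medskip

This last statement is much softer than Theorem \ref{main}. It follows from a
separability argument in the manner of Connes \cite{Connes}, Popa
\cite{PopaCorr}, \cite{PopaICM} and Ozawa \cite{Ozawa}. The examples are
amplifications of group factors by generic real numbers. We do not know whether
every property (T) factor has \emph{some} real amplification that is generated by
a Kazhdan group.

The proof of Theorem \ref{main} occupies sections 2--4. In section 2 we replace
the linear relations of $A$ by orthogonality relations between projections.
Presentations of this sort are familiar from hypergraph $C^*$-algebras
\cite{Fritz}. In section 3 we prove a quantitative analogue of Gleason's theorem
\cite{Gleason} on the discrete cube. In section 4 we use it to show that a
harmonic cocycle of our group is a quadratic function of the diagonal of the
cube, and we read off a derivation from its coefficients. The positivity
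contributed by commuting generators was exploited by Kaluba, Kielak and Nowak
\cite{KKN} for $\operatorname{Aut}(F_n)$, and Nitsche \cite{Nitsche} treated the
same groups through harmonic cocycles as $n\to\infty$. A related recent result is
that of Fournier-Facio, Sauer and Schesler \cite{FSS}, who prove property (T) for
the higher Brin--Thompson groups and recover the theorem of \cite{EJ} for large
$n$. Our argument needs no limit in $n$, because the estimate of section 3 forces
the error terms to vanish exactly.

\section{Preliminaries}

\textbf{1.1. Rings and derivations.}

\noindent A \emph{$\ast$-ring} is a nonzero unital associative $\ast$-algebra over
$\Q$. Spans and linear maps are over $\Q$. A $\ast$-ring $A$ is \emph{of unitary
type} if it is generated, as a $\ast$-ring, by the entries of a unitary
$u\in M_k(A)$. A \emph{symmetry} is a self-adjoint unitary.

A \emph{Hilbert bimodule} over $A$ is a complex Hilbert space $\HH$ with commuting
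unital $\ast$-representations of $A$ and $A^{op}$ by bounded operators. A
\emph{derivation} is a linear map $\delta:A\to\HH$ with
$\delta(ab)=a\delta(b)+\delta(a)b$. It is \emph{inner} if
$\delta(a)=a\xi-\xi a$ for some $\xi\in\HH$. We say that $A$ is \emph{rigid} if
every derivation into every Hilbert bimodule is a pointwise limit of inner
derivations.

A \emph{cocycle} for a unitary representation $\pi$ of a group $G$ is a map $b$
with $b(gh)=b(g)+\pi(g)b(h)$. The cocycles $g\mapsto\pi(g)\xi-\xi$ are the
\emph{coboundaries}. If $A$ is spanned by a group $G$ of unitaries and $\delta$
is a derivation, then
\begin{equation}\label{cocycle}
b(g)=\delta(g)g^{-1}
\end{equation}
is a cocycle for $\pi(g)\xi=g\xi g^{-1}$, and $\delta$ is inner exactly when $b$
is a coboundary.

Suppose $G$ is generated by a finite set $S$ of elements with $s^2=1$. Every
cocycle satisfies $\pi(s)b(s)=-b(s)$, and hence
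\begin{equation}\label{harmonic}
\sum_{s\in S}\langle b(s),\pi(s)\xi-\xi\rangle
=-2\Big\langle\sum_{s\in S}b(s),\xi\Big\rangle .
\end{equation}
We call $b$ \emph{harmonic} if $\sum_{s\in S}b(s)=0$, and we call a derivation
harmonic if its cocycle (\ref{cocycle}) is. By (\ref{harmonic}), a harmonic
cocycle which is a pointwise limit of coboundaries is zero.

\begin{lemma}\label{basic}
Suppose $A$ is a $\ast$-ring.

\begin{enumerate}
\item If $A$ is rigid, then so are its quotients and the rings $M_k(A)$.

\item If $A$ is spanned by a group generated by a finite set $S$ of symmetries,
then $A$ is rigid if and only if it has no nonzero harmonic derivation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The claim about quotients is clear. Let $\delta:M_k(A)\to\HH$ be a
derivation. The signed permutation matrices form a finite group spanning
$M_k(\Q)$, so after subtracting an inner derivation we can assume that $\delta$
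vanishes on the matrix units $e_{ij}$. Then $\delta$ restricts to a derivation
from $A\cong e_{11}M_k(A)e_{11}$ to $e_{11}\HH e_{11}$. If this restriction is
the limit of the inner derivations given by vectors $\xi_\lambda$, then $\delta$
is the limit of those given by $\sum_ie_{i1}\xi_\lambda e_{1i}$.

(2) The map $\delta\mapsto(\delta(s)s)_{s\in S}$ identifies the derivations into
$\HH$ with a closed subspace of $\HH^S$, and pointwise convergence with norm
convergence. By (\ref{harmonic}), the harmonic derivations form the orthogonal
complement of the inner ones.
\end{proof}

\noindent\textbf{1.2. Background theorem.}

\noindent We will use three facts about Kazhdan groups. The first is Delorme's
theorem (see \cite[Section 2.12]{BHV}). The other two are due to Shalom
\cite[Section 6]{Shalom}.

\begin{theorem}\label{background}
\mbox{}

\begin{enumerate}
\item Every cocycle for a unitary representation of a Kazhdan group is a
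coboundary.

\item If a finitely generated group is not a Kazhdan group, then some cocycle for
some unitary representation of it is not a pointwise limit of coboundaries.

\item Every Kazhdan group is a quotient of a finitely presented Kazhdan group.
\end{enumerate}
\end{theorem}

\section{Orthogonality relations}

We say that two symmetries $s,t$ in a $\ast$-ring $A$ are \emph{orthogonal} if
$(1-s)(1-t)=0$. Taking adjoints, we see that orthogonal symmetries commute.

Suppose $G$ is a group of unitaries in $A$ with $-1\in G$. We write $[g]$ for the
element of the group ring $\Q[G]$ corresponding to $g$. Let $\OO(G)$ be the
quotient of $\Q[G]$ by the ideal generated by the projections
\begin{equation}\label{relations}
\tfrac12(1+[-1])\qquad\text{and}\qquad\tfrac14(1-[s])(1-[t]),
\end{equation}
where $s,t$ run over all pairs of orthogonal symmetries in $G$. These are the
relations that our group will be able to detect. In this section we show that,
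after passing to matrices, no others are needed.

The first lemma is the analogue for rings of Theorem \ref{background}(3).

\begin{lemma}\label{finite}
Suppose a rigid $\ast$-ring $A$ is spanned by a group $G$ generated by a finite
set $S$ of symmetries. Then there are finitely many elements in the kernel of
$\Q[G]\to A$ such that the quotient of $\Q[G]$ by the $\ast$-ideal they generate
is rigid.
\end{lemma}

\begin{proof}
List the kernel as $x_1,x_2,\ldots$, and let $A_j$ be the quotient by the
$\ast$-ideal generated by $x_1,\ldots,x_j$. Assume that no $A_j$ is rigid. By
Lemma \ref{basic} there are harmonic derivations $\delta_j:A_j\to\HH_j$ with
$\sum_{s\in S}\|\delta_j(s)\|^2=1$. Then $\|\delta_j(g)\|$ is at most the word
length of $g$. So the $\delta_j$ define a nonzero harmonic derivation $\delta$ of
$\Q[G]$ into a Hilbert space ultraproduct of the $\HH_j$ along a free
ultrafilter. Each $x_i$ acts there as zero on both sides, and $\delta(x_i)=0$.
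Thus $\delta$ is a nonzero harmonic derivation of $A$, which contradicts Lemma
\ref{basic}.
\end{proof}

\begin{proposition}\label{presentation}
Suppose $A$ is a rigid $\ast$-ring of unitary type. Then for some $k$ there is a
finite set of symmetries in $M_k(A)$, containing $-1$, such that the group $G'$
they generate spans $M_k(A)$ and $\OO(G')$ is rigid.
\end{proposition}

\begin{proof}
If the entries of the unitary $u\in M_l(A)$ generate $A$, then $M_{2l}(A)$ is
generated by the symmetry
$\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$, the transposition
matrices and the diagonal sign matrices. So by Lemma \ref{basic} we can assume
that $A$ itself is spanned by a group $G$ generated by a finite set $S\ni-1$ of
symmetries.

By Lemma \ref{finite} there is a rigid quotient $A_0$ of $\Q[G]$ defined by
$[-1]=-1$ and by finitely many relations
\begin{equation}\label{linear}
[g_1]+\cdots+[g_r]=0
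\end{equation}
which hold in $A$. Here we have cleared denominators, absorbed the signs into the
$g_j$, and allowed repetitions. By doubling each relation and adding terms
$[1]+[-1]$, we can assume that all of them have the same length $r\geq4$ and that
$r$ is a power of $2$.

For $g\in G$, let $g^{(i)}\in M_r(A)$ be the diagonal matrix with $g$ in the
$i$-th place and $1$ elsewhere. Let $J$ be the $r\times r$ matrix with all
entries $1$, and put $e=J/r$ and $\rho=1-2e$. Let $G'$ be generated by $-1$,
$\rho$, the transposition matrices, and the $s^{(i)}$ with $s\in S$. Clearly $G'$
spans $M_r(A)$. The remaining computations take place in $\OO(G')$.

Note first that if $t_1,\ldots,t_r\in G'$ are pairwise orthogonal symmetries with
product $-1$, then the projections $(1-[t_i])/2$ are pairwise orthogonal and have
sum $1$. This applies to $q_i=(1-[(-1)^{(i)}])/2$.

A transposition fixing $j$ is orthogonal to $(-1)^{(j)}$. Hence, for a permutation
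$\sigma$, the element $[\sigma]q_j$ depends only on $j$ and $i=\sigma(j)$. Call it
$q_{ij}$. Since $[\sigma]q_j[\sigma]^{-1}=q_{\sigma(j)}$, the $q_{ij}$ are matrix
units. Thus $\OO(G')=M_r(C)$, where $C$ is their commutant, and $[\sigma]$ is the
usual permutation matrix.

The formula $\varphi(g)=[g^{(1)}\cdots g^{(r)}]$ defines a homomorphism from $G$
to the unitary group of $C$, and $\varphi(-1)=-1$. For $s\in S$ and $j\neq i$,
the symmetry $s^{(i)}$ is orthogonal to $(-1)^{(j)}$. Hence $[g^{(i)}]q_j=q_j$
for all $g\in G$, and therefore
\[
[g^{(i)}]=1+q_i(\varphi(g)-1).
\]

Let $\bar e=(1-[\rho])/2$. Since $\rho$ is orthogonal to all transpositions, we
have $[\sigma]\bar e=\bar e=\bar e[\sigma]$ for every $\sigma$. So $\bar e=cJ/r$
for some $c\in C$. Let $D_1,\ldots,D_r\in G'$ be the diagonal matrices whose
diagonals are the rows of an $r\times r$ Hadamard matrix. The symmetries
$D_i\rho D_i$ are pairwise orthogonal and have product $-1$. Hence
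\[
1=\sum_i[D_i]\,\bar e\,[D_i]=c .
\]
It follows that all the generators lie in $M_r(\operatorname{span}\varphi(G))$,
so $C$ is spanned by $\varphi(G)$.

Finally, consider one of the relations (\ref{linear}), and let
$d=\operatorname{diag}(g_1,\ldots,g_r)\in G'$. Then $ede=0$ in $M_r(A)$, so $\rho$
and $d\rho d^{-1}$ are orthogonal. Hence $\bar e[d]\bar e=0$, which says that
$\varphi(g_1)+\cdots+\varphi(g_r)=0$. Thus $C$ is a quotient of $A_0$, and
$\OO(G')=M_r(C)$ is rigid by Lemma \ref{basic}.
\end{proof}

\section{Frame functions on the cube}

In this section and the next one, $n\geq2^{15}$ is a power of $2$. Products of
vectors in $\Q^n$ are taken coordinatewise. Let
\[
\EE=\{v\in\{1,-1\}^n:\ v\text{ has an even number of entries }-1\},
\]
and for $v\in\EE$ let $P_v=vv^T/n$ be the projection onto the line through $v$.
Let $W$ be the group of signed permutation matrices with an even number of
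entries $-1$. It acts transitively on the ordered pairs of orthogonal vectors in
$\EE$.

By a \emph{quadruple} we mean four pairwise orthogonal vectors
$v_1,\ldots,v_4\in\EE$ with $v_1v_2v_3v_4=(1,\ldots,1)$. Its \emph{companion}
consists of the vectors
\[
v_i'=v_i-\tfrac12(v_1+v_2+v_3+v_4),\qquad 1\leq i\leq4 .
\]
The four vectors of a quadruple agree in exactly $n/4$ coordinates and add up to
$0$ in the others. So $v_i'$ is obtained from $v_i$ by changing the sign in those
$n/4$ coordinates. Thus the companion is again a quadruple. It has the same span,
and $\langle v_i,v_j'\rangle=\pm n/2$ for all $i,j$.

The set $\EE$ is a group. Its characters are the functions
$\chi_T(v)=\prod_{i\in T}v(i)$, where $T\subset\{1,\ldots,n\}$ is determined up to
taking the complement. For each character we fix one such $T$ with $|T|\leq n/2$.
A function $f$ from $\EE$ to a Hilbert space has an expansion
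$f=\sum_T\hat f(T)\chi_T$. If $f$ is \emph{even}, that is $f(-v)=f(v)$, then only
sets of even size occur. We write
\[
N_t(f)=\sum_{|T|=t}\|\hat f(T)\|^2,\qquad N_{\geq4}(f)=\sum_{t\geq4}N_t(f).
\]
Below, $\mathbb{E}_h$ denotes the average over $h\in W$.

\begin{lemma}\label{gleason}
Suppose $f$ is an even function from $\EE$ to a Hilbert space.

\begin{enumerate}
\item If $v,w\in\EE$ are orthogonal, then
\[
\mathbb{E}_h\langle f(hv),f(hw)\rangle\leq
N_0(f)-\frac{N_2(f)}{n-1}+\frac{3N_{\geq4}(f)}{(n-1)(n-3)}.
\]

\item If $v_1,\ldots,v_4$ is a quadruple, then
\[
\mathbb{E}_h\Big\|\sum_{i=1}^4f(hv_i)-\sum_{i=1}^4f(hv_i')\Big\|^2
\geq2N_{\geq4}(f).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\kappa_j(t)$ be the average of $(-1)^{|T\cap I|}$ over all sets $T$ of size
$t$, where $I$ is any set of size $j$. If $v,w\in\EE$ differ in $j$ coordinates,
then averaging first over signs and then over permutations gives
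\begin{equation}\label{average}
\mathbb{E}_h\langle f(hv),f(hw)\rangle=\sum_t\kappa_j(t)N_t(f).
\end{equation}

(1) The number $\binom nt\kappa_{n/2}(t)$ is the coefficient of $x^t$ in
$(1-x^2)^{n/2}$. Hence $\kappa_{n/2}(0)=1$ and, for even $t$,
\[
\kappa_{n/2}(t+2)=-\frac{t+1}{n-t-1}\,\kappa_{n/2}(t).
\]
So $\kappa_{n/2}(2)=-1/(n-1)$, and
\begin{equation}\label{half}
|\kappa_{n/2}(t)|\leq\frac{3}{(n-1)(n-3)}\qquad\text{for even }t,\quad
4\leq t\leq n/2 .
\end{equation}
Now (1) follows from (\ref{average}).

(2) Each $v_i$ differs from one of $\pm v_j'$ in $n/4$ coordinates. So by
(\ref{average}) the left side of (2) equals $\sum_tc_tN_t(f)$, where
\[
c_t=8+24\kappa_{n/2}(t)-32\kappa_{n/4}(t).
\]
Taking $f$ to be a character shows that $c_t\geq0$ for every even $t\leq n/2$. It
remains to show that $c_t\geq2$ when $t\geq4$.

Divide $\{1,\ldots,n\}$ into $q=n/4$ blocks of size $4$, and form $I$ by choosing
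one point at random from each block. For a fixed $T$, the mean of
$(-1)^{|T\cap I|}$ is the product of the numbers $1-|T\cap B|/2$ over the blocks
$B$. If at least three blocks meet both $T$ and its complement, this product is at
most $1/8$ in absolute value.

Put $l=\lfloor t/4\rfloor$, so that $1\leq l\leq q/2$. Every other set $T$ of size
$t$ consists of a subset of the union of two blocks together with at most $l$
whole blocks. There are at most $2^8q^2\binom ql$ such sets. On the other hand, by
choosing $l$ or $l+1$ points from each of four sets of size $q$ we get
\[
\binom nt\geq\binom ql^4\geq q^3\binom ql .
\]
Therefore
\[
|\kappa_{n/4}(t)|\leq\frac18+\frac{2^8}{q}\leq\frac5{32}.
\]
Together with (\ref{half}) this gives $c_t\geq2$.
\end{proof}

Let $\XX$ be the space of symmetric matrices in $M_n(\Q)$ with constant diagonal.
The functions $1$ and $v\mapsto v(i)v(j)$, $i<j$, are linearly independent on
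$\EE$. Hence the $P_v$ span $\XX$, and an even function $f$ has $N_{\geq4}(f)=0$
exactly when $f(v)=\Phi(P_v)$ for a linear map $\Phi$ on $\XX$.

\begin{lemma}\label{slice}
Suppose $v\in\EE$ and $F$ is a linear map on $\XX$ such that $F(P_w)=0$ for all
$w\in\EE$ orthogonal to $v$. Then $F(X)=\Lambda(Xv)$ for some linear map
$\Lambda$ on $\Q^n$.
\end{lemma}

\begin{proof}
We can assume that $v=(1,\ldots,1)$. Write
$F(ww^T)=a+\sum_{i<j}a_{ij}w(i)w(j)$, and set $a_{ji}=a_{ij}$. This expression
vanishes for all sign vectors $w$ with sum $0$. Fix distinct $i,j,k,l$, and
consider such vectors with $w(i)=-w(j)=\alpha$, $w(k)=-w(l)=\beta$ and the other
entries fixed. The coefficient of $\alpha\beta$ gives
\[
a_{ik}-a_{il}-a_{jk}+a_{jl}=0 .
\]
Hence $c_i=(a_{ij}+a_{ik}-a_{jk})/2$ does not depend on $j$ and $k$, and
$a_{ij}=c_i+c_j$. Let $\Lambda(x)=\sum_ix(i)c_i$. Then for every $w\in\EE$,
\[
F(ww^T)=\Lambda(ww^Tv)+a-\sum_ic_i .
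\]
Taking $w\perp v$ shows that the constant term is zero. Since the matrices $ww^T$
span $\XX$, the lemma follows.
\end{proof}

\section{Property (T) for groups of unitary matrices}

Suppose $A$ is a $\ast$-ring, $S\subset A$ is a set of $m$ symmetries with
$-1\in S$, and $G$ is the group generated by $S$. For $g\in G$ and a subspace
$U\subset\Q^n$ with orthogonal projection $P_U$, define a unitary
\[
g_U=1+P_U\otimes(g-1)\in M_n(\Q)\otimes A=M_n(A).
\]
We write $g_v$ when $U$ is the line through $v$. The following facts are
immediate.

\begin{enumerate}
\item[(a)] The map $g\mapsto g_U$ is a homomorphism, and $hg_Uh^{-1}=g_{hU}$ for
$h\in W$.

\item[(b)] If $U\perp V$, then $g_U$ commutes with $g'_V$ for all $g,g'\in G$, and
$g_Ug_V=g_{U+V}$.

\item[(c)] If $s,t\in G$ are orthogonal symmetries, then $s_U$ commutes with $t_V$
for \emph{all} $U$ and $V$.
\end{enumerate}

Let $\Gamma_n$ be the group generated by $W$ and the elements $s_v$ with $s\in S$
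and $v\in\EE$.

\begin{theorem}\label{core}
Suppose $\OO(G)$ is rigid, and $n$ is a power of $2$ with
$n\geq\max(2^{15},30\sqrt m)$. Then $\Gamma_n$ is a Kazhdan group.
\end{theorem}

The proof takes three lemmas. In all of them $n$ is as in the theorem, $\pi$ is a
unitary representation of $\Gamma_n$ on $\HH$, and $b$ is a cocycle for $\pi$ such
that
\begin{equation}\label{standing}
b|_W=0\qquad\text{and}\qquad\sum_{v\in\EE}\sum_{s\in S}b(s_v)=0 .
\end{equation}
The first condition and (a) give
\begin{equation}\label{equivariant}
b(g_{hv})=\pi(h)b(g_v),\qquad h\in W.
\end{equation}

\begin{lemma}\label{tame}
For every $v\in\EE$ we have $\sum_{s\in S}b(s_v)=0$. If $v,w\in\EE$ are
orthogonal, then $\pi(g'_w)b(g_v)=b(g_v)$ for all $g,g'\in G$.
\end{lemma}

\begin{proof}
Suppose $v\perp w$ and $s,t\in S$. Since $s_v$ and $t_w$ commute, the cocycle
identity gives
\[
(1-\pi(t_w))b(s_v)=(1-\pi(s_v))b(t_w).
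\]
Let $d_{s,t}$ be the norm of this vector. By (\ref{equivariant}) it does not
depend on the pair $v,w$. The projections $p=(1-\pi(s_v))/2$ and
$q=(1-\pi(t_w))/2$ commute, and $pb(s_v)=b(s_v)$, $qb(t_w)=b(t_w)$. Hence
\[
\langle b(s_v),b(t_w)\rangle=\langle qb(s_v),pb(t_w)\rangle=\tfrac14d_{s,t}^2 .
\]
So the even function $f(v)=\sum_{s\in S}b(s_v)$ satisfies
\begin{equation}\label{omega}
\langle f(v),f(w)\rangle=\omega:=\frac14\sum_{s,t\in S}d_{s,t}^2
\qquad\text{whenever }v\perp w .
\end{equation}

Suppose $v_1,\ldots,v_4$ is a quadruple with span $U$. Then
$s_U=s_{v_1}s_{v_2}s_{v_3}s_{v_4}$, and therefore
\[
\Big\|b(s_U)-\sum_ib(s_{v_i})\Big\|
\leq\sum_{j<i}\|(\pi(s_{v_j})-1)b(s_{v_i})\|=6d_{s,s}.
\]
The same holds for the companion, which also spans $U$. Summing over $s$ we get
\[
\Big\|\sum_if(v_i)-\sum_if(v_i')\Big\|\leq12\sum_{s\in S}d_{s,s}
\leq24\sqrt{m\omega}.
\]
By Lemma \ref{gleason}(2), $N_{\geq4}(f)\leq288m\omega$. By (\ref{standing}),
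$N_0(f)=0$. So (\ref{omega}) and Lemma \ref{gleason}(1) give
\[
\omega+\frac{N_2(f)}{n-1}\leq\frac{864m}{(n-1)(n-3)}\,\omega .
\]
By the choice of $n$ the fraction on the right is less than $1$. Hence $\omega=0$
and $N_2(f)=N_{\geq4}(f)=0$, so $f=0$.

Since $\omega=0$, all the $d_{s,t}$ vanish. Thus for $v\perp w$ the vectors
$b(s_v)$ lie in the subspace fixed by all $\pi(g'_w)$. By (b) this subspace is
invariant under all $\pi(g_v)$, so it contains every $b(g_v)$.
\end{proof}

\begin{lemma}\label{quadratic}
For each $g\in G$ there is a linear map $\Phi_g:\XX\to\HH$ with
$\Phi_g(P_v)=b(g_v)$ for all $v\in\EE$. Moreover:

\begin{enumerate}
\item $\sum_{s\in S}\Phi_s=0$.

\item $\Phi_g(hXh^{-1})=\pi(h)\Phi_g(X)$ for $h\in W$.

\item $\Phi_{gg'}=\Phi_g+\pi(g_{\Q^n})\Phi_{g'}$.

\item For $g,g'\in G$ and $v\in\EE$, the vector $(\pi(g'_v)-1)\Phi_g(X)$ is a
linear function of $Xv$.
\end{enumerate}
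\end{lemma}

\begin{proof}
If $v_1,\ldots,v_4$ is a quadruple with span $U$, then Lemma \ref{tame} gives
\[
\sum_ib(g_{v_i})=b(g_U)=\sum_ib(g_{v_i'}).
\]
So $\Phi_g$ exists by Lemma \ref{gleason}(2). It is enough to check (1)--(3) at
$X=P_v$. Statements (1) and (2) come from Lemma \ref{tame} and
(\ref{equivariant}).

The products of $v$ with the rows of the Walsh--Hadamard matrix form an orthogonal
basis of $\Q^n$ which lies in $\EE$ and contains $v$. So $g_{\Q^n}\in\Gamma_n$, and
by Lemma \ref{tame} we have $\pi(g_{\Q^n})b(g'_v)=\pi(g_v)b(g'_v)$. Now (3) is the
cocycle identity. Statement (4) follows from Lemmas \ref{tame} and \ref{slice}.
\end{proof}

So far the relations of $A$ have played no role. They enter in the next lemma.

\begin{lemma}\label{vanish}
If $\OO(G)$ is rigid, then $b=0$.
\end{lemma}

\begin{proof}
Index the coordinates by $\{1,-1\}^{\log_2n}$, and let $r_1,r_2,\ldots\in\EE$ be
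the coordinate functions. Their products are the rows of the Walsh--Hadamard
matrix. Consider the quadruples
\[
(e_1,\ldots,e_4)=(1,r_1,r_2,r_1r_2),\qquad
(e_5,\ldots,e_8)=(r_3e_1,\ldots,r_3e_4).
\]
Let $U_1$ and $U_2$ be their spans. Let $\EE_1\subset U_1$ consist of the first
quadruple and its companion, and let $\EE_2\subset U_2$ consist of the second
quadruple and its companion. The spaces $U_1,U_2,r_4U_1,r_4U_2$ are pairwise
orthogonal. For $g\in G$ and $v\in\EE_1\cup\EE_2$ put
\[
\rho_v(g)=\pi(g_v\,g_{r_4v}),\qquad
L(g)=\pi(g_{U_1+r_4U_1}),\qquad R(g)=\pi(g_{U_2+r_4U_2}).
\]
Then $L(g)$ is the product of the $\rho_v(g)$ over either of the two quadruples in
$\EE_1$, and similarly for $R(g)$ and $\EE_2$.

Let $\KK\subset\HH^{16}$ be the Hilbert space of all bilinear maps
$\theta:U_1\times U_2\to\HH$ such that, for all $g\in G$,
\[
\rho_v(g)\theta(u,w)=\theta(u,w)\quad\text{whenever }
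v\in\EE_1\cup\EE_2\text{ is orthogonal to both }u\text{ and }w .
\]
By (b), the operators $L(g)$ and $R(g)$ normalize each group $\rho_v(G)$. So
composition with them defines two commuting unitary representations of $G$ on
$\KK$, which we again call $L$ and $R$.

Suppose $v\in\EE_1$ and $\theta\in\KK$. The three other vectors of the quadruple
containing $v$ are orthogonal to $v$ and to $U_2$, so
$\rho_v(g)\theta(v,w)=L(g)\theta(v,w)$. Writing $u=P_vu+(1-P_v)u$, we obtain
\begin{equation}\label{tautological}
(\rho_v(g)-1)\,\theta(u,w)=\big((L(g)-1)\theta\big)(P_vu,w).
\end{equation}

\medskip

\textbf{Claim 1}: If $s,t\in G$ are orthogonal symmetries, then
$(L(s)-1)(L(t)-1)=0$ and $(R(s)-1)(R(t)-1)=0$ on $\KK$.

Proof: For $v,v'\in\EE_1$, the operators $\rho_v(s)$ and $\rho_{v'}(t)$ commute by
(c). Applying (\ref{tautological}) twice, in both orders, gives
\[
\big((L(s)-1)(L(t)-1)\theta\big)(P_vP_{v'}u,w)
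=\big((L(t)-1)(L(s)-1)\theta\big)(P_{v'}P_vu,w).
\]
Take $v=e_i$, $v'=e_1'$ and $u=e_j$, where $i,j\leq4$ and $i\neq j$. Then
$P_vu=0$ and $P_vP_{v'}u=\pm e_i/4$. So $(L(s)-1)(L(t)-1)\theta$ vanishes at
$(e_i,w)$ for all $i\leq4$ and all $w$. The proof for $R$ is the same.

\medskip

For $u\in U_1$ and $w\in U_2$ let
\[
X(u,w)=uw^T+wu^T-(r_4u)(r_4w)^T-(r_4w)(r_4u)^T .
\]
This symmetric matrix has zero diagonal, so it lies in $\XX$. Define
$\theta_g(u,w)=\Phi_g(X(u,w))$.

\medskip

\textbf{Claim 2}: The map $g\mapsto\theta_g$ is a harmonic cocycle of $G$ for the
representation $g\mapsto L(g)R(g)$ on $\KK$.

Proof: If $v\in\EE_1\cup\EE_2$ is orthogonal to $u$ and $w$, then $X(u,w)$
annihilates $v$ and $r_4v$. So $\theta_g\in\KK$ by Lemma \ref{quadratic}(4). The
matrix $X(u,w)$ also annihilates all rows of the Walsh--Hadamard matrix other than
the sixteen vectors $e_i$ and $r_4e_i$. Hence, by the same statement,
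$\pi(g_{\Q^n})\theta_{g'}=L(g)R(g)\theta_{g'}$. The claim now follows from parts
(3) and (1) of Lemma \ref{quadratic}.

\medskip

\textbf{Claim 3}: $\theta_g=0$ for all $g\in G$.

Proof: The element $z=-1$ is central in $G$. So $\KK$ is the direct sum of the four
joint eigenspaces of $L(z)$ and $R(z)$, and each of them is invariant under $L$ and
$R$. The component of our cocycle in each eigenspace is harmonic. Hence it is
enough to show that each component, which we still write as $\theta_g$, is a limit
of coboundaries.

If $L(z)R(z)=-1$, then $\theta_{zg}=\theta_{gz}$ gives
$2\theta_g=\theta_z-L(g)R(g)\theta_z$. This is a coboundary.

If $L(z)=R(z)=1$, apply Claim 1 to the orthogonal symmetries $s$ and $-s$. We get
$L(s)=R(s)=1$ for all $s\in S$. Then $\theta_s=-\theta_s$, so this component is
zero.

If $L(z)=R(z)=-1$, define $g\cdot\eta\cdot g'=L(g)R(g')^{-1}\eta$. By Claim 1 the
projections (\ref{relations}) act as zero on both sides, so we have a Hilbert
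bimodule over $\OO(G)$. The formula $\delta([g])=\theta_g\cdot g$ defines a
derivation of $\Q[G]$. If $p$ is one of the projections (\ref{relations}), then
$\delta(p)=p\cdot\delta(p)+\delta(p)\cdot p=0$. Hence $\delta$ vanishes on the
ideal they generate and is a derivation of $\OO(G)$. Since $\OO(G)$ is rigid, this
component is a limit of coboundaries too.

\medskip

We can now finish the proof. Suppose $v,w\in\EE$ are orthogonal, and choose
$h\in W$ with $he_1=v$ and $he_5=w$. The matrix $Y=hX(e_1,e_5)h^{-1}$ satisfies
$Yv=nw$, and $\Phi_g(Y)=0$ by Claim 3 and Lemma \ref{quadratic}(2). For a fixed
$v$, these vectors $w$ span $v^\perp$. So Lemma \ref{quadratic}(4) shows that
\[
\pi(g'_v)\Phi_g(X)=\Phi_g(X)\qquad\text{whenever }X\in\XX\text{ and }
\langle Xv,v\rangle=0 .
\]
This applies to $X=P_{e_1}-P_{e_2}$ and $v=e_1',\ldots,e_4'$. Therefore, for
$s\in S$, the vector $b(s_{e_1})-b(s_{e_2})$ is fixed by $\pi(s_{U_1})$. But
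$s_{U_1}=s_{e_1}s_{e_2}s_{e_3}s_{e_4}$, so by Lemma \ref{tame} the same operator
changes the sign of this vector. Hence $b(s_{e_1})=b(s_{e_2})$. The operator
$\pi(s_{e_1})$ changes the sign of the left side and fixes the right side, so both
are zero. By (\ref{equivariant}), $b$ vanishes on all the generators of $\Gamma_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{core}]
Assume that $\Gamma_n$ is not a Kazhdan group. By Theorem \ref{background}(2) there
is a cocycle, for some unitary representation $\pi$, which is not a limit of
coboundaries. Since $W$ is finite, we can assume that it vanishes on $W$. The
cocycles vanishing on $W$ form a Hilbert space under
\[
\|b\|^2=\sum_{v\in\EE}\sum_{s\in S}\|b(s_v)\|^2,
\]
and the coboundaries of $W$-fixed vectors are not dense in it. Let $b\neq0$ be
orthogonal to them. As in (\ref{harmonic}), the vector $\sum_v\sum_sb(s_v)$ is
orthogonal to all $W$-fixed vectors. By (\ref{equivariant}) it is itself $W$-fixed,
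so it is zero. Thus $b$ satisfies (\ref{standing}), and Lemma \ref{vanish} gives
$b=0$, a contradiction.
\end{proof}

\begin{theorem}\label{main}
Suppose $A$ is a $\ast$-ring of unitary type. The following are equivalent:

\begin{enumerate}
\item $A$ is rigid.

\item For some $n$, $M_n(A)$ is the linear span of a Kazhdan group of unitaries.

\item Every derivation of $A$ into a Hilbert bimodule is inner.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. Choose $G'\subset M_k(A)$ as in Proposition
\ref{presentation}. Applying Theorem \ref{core} to the ring $M_k(A)$ and the group
$G'$, we get a Kazhdan group $\Gamma_n\subset M_n(M_k(A))$. Its span is a subring.
This subring contains $M_n(\Q)$, which is the span of $W$, and it contains
$P_v\otimes(g-1)$ for all $g\in G'$. Since $G'$ spans $M_k(A)$, the subring is all
of $M_{nk}(A)$.

$(2)\Rightarrow(3)$. A derivation $\delta:A\to\HH$, applied entrywise, gives a
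derivation $M_n(A)\to M_n(\HH)$. By (\ref{cocycle}) and Theorem
\ref{background}(1), the latter is implemented by some matrix $(\xi_{ij})$. Then
$\delta(a)=a\xi_{11}-\xi_{11}a$ for all $a\in A$.

$(3)\Rightarrow(1)$ is trivial.
\end{proof}

\noindent\textbf{Remark.} Since the group in (2) spans $M_n(A)$, inequivalent
irreducible $\ast$-representations of $A$ of dimension $N$ give inequivalent
irreducible unitary representations of the group of dimension $nN$. So, up to a
constant factor in the dimension, a lower bound for the representation growth of a
rigid $\ast$-ring of unitary type is also attained by a single Kazhdan group.

\section{$C^*$-algebras and $II_1$ factors}

In this section ``generated'' means generated as a $C^*$-algebra or as a von
Neumann algebra, whichever is appropriate.

\begin{theorem}\label{completion}
Suppose $\MM$ is a unital $C^*$-algebra or a von Neumann algebra. The following are
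equivalent:

\begin{enumerate}
\item Some $M_n(\MM)$ is generated by a Kazhdan group of unitaries.

\item Some $M_k(\MM)$ is generated by a rigid $\ast$-subring of unitary type.
\end{enumerate}
\end{theorem}

\begin{proof}
$(1)\Rightarrow(2)$. A Kazhdan group has finitely many generators
$g_1,\ldots,g_l$. Its rational span is the $\ast$-ring generated by the entries of
$\operatorname{diag}(g_1,\ldots,g_l)$, and it is rigid by (\ref{cocycle}) and
Theorem \ref{background}(1).

$(2)\Rightarrow(1)$. If $A$ generates $M_k(\MM)$, then $M_n(A)$ generates
$M_{nk}(\MM)$. So the statement follows from Theorem \ref{main}.
\end{proof}

Let $\Pol(\mathbb{G})$ denote the Hopf $\ast$-algebra of a compact quantum group
$\mathbb{G}$, let $C(\mathbb{G})$ be any $C^*$-completion of it, and let
$L^\infty(\mathbb{G})$ be the von Neumann algebra of its Haar state. We say that
$\mathbb{G}$ is \emph{defined over $\Q$} if
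$\Pol(\mathbb{G})=A\otimes_\Q\mathbb{C}$, where $A$ is the $\ast$-ring generated
by the entries of a finite-dimensional unitary corepresentation. This holds when
$\Pol(\mathbb{G})$ is presented by such a corepresentation and by intertwiners with
rational entries. The quantum groups that Vaes and Valvekens \cite{VV} attach to
triangle presentations are of this form.

\begin{corollary}\label{quantum}
Suppose $\mathbb{G}$ is a compact quantum group defined over $\Q$ whose dual has
property (T). Then, for some $n$, both $M_n(C(\mathbb{G}))$ and
$M_n(L^\infty(\mathbb{G}))$ are generated by a Kazhdan group of unitaries.
\end{corollary}

\begin{proof}
By Theorem \ref{main} it is enough to show that $A$ is rigid. We use two known
consequences of property (T). By Fima \cite{Fima}, $\mathbb{G}$ is of Kac type, so
its antipode $\mathsf{S}$ commutes with the involution. By Kyed \cite{Kyed}, if
$\pi$ is a unital $\ast$-representation of $\Pol(\mathbb{G})$ on a Hilbert space
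and $c$ is a complex linear map with $c(ab)=\pi(a)c(b)+c(a)\varepsilon(b)$, then
$c(a)=\pi(a)\xi-\varepsilon(a)\xi$ for some vector $\xi$.

Suppose $\delta:A\to\HH$ is a derivation. The two actions and $\delta$ extend to
$\Pol(\mathbb{G})$ by complex linearity. In Sweedler's notation, put
\[
\pi(a)\xi=a_{(1)}\,\xi\,\mathsf{S}(a_{(2)}),\qquad
c(a)=\delta(a_{(1)})\,\mathsf{S}(a_{(2)}).
\]
Then $\pi$ is a $\ast$-representation, and
\[
c(ab)=\big(a_{(1)}\delta(b_{(1)})+\delta(a_{(1)})b_{(1)}\big)
\mathsf{S}(b_{(2)})\mathsf{S}(a_{(2)})=\pi(a)c(b)+c(a)\varepsilon(b).
\]
With $\xi$ as in Kyed's theorem, we get
$\delta(a)=c(a_{(1)})a_{(2)}=a\xi-\xi a$.
\end{proof}

It remains to compare the conditions of Theorem \ref{completion} with property (T).
For a $II_1$ factor $\MM$ and $t>0$, let $\MM^t$ denote the amplification of $\MM$
by $t$. Separability was combined with Theorem \ref{background}(3) in a similar way
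by Popa \cite{PopaICM}.

\begin{theorem}\label{countable}
Suppose $\MM$ is a separable $II_1$ factor. There are only countably many $t>0$ for
which $\MM^t$ contains a Kazhdan group of unitaries with trivial relative
commutant.
\end{theorem}

\begin{proof}
Let $\mathcal{N}=\MM\,\overline{\otimes}\,B(\ell^2)$, and write
$\MM^t=p_t\mathcal{N}p_t$, where $p_t$ is a projection of trace $t$. Assume that the
statement is false. There are only countably many finitely presented groups. So by
Theorem \ref{background}(3) there are a single Kazhdan group $\Gamma$, a number
$c>0$, and uncountably many $t\geq c$ with a homomorphism
$\pi_t:\Gamma\to\mathcal{U}(p_t\mathcal{N}p_t)$ whose image has trivial relative
commutant.

Let $(F,\varepsilon)$ be a Kazhdan pair for $\Gamma$ with $1\in F$ and
$\varepsilon\leq1$. Since $L^2(\mathcal{N})$ is separable, there are $s\neq t$ among
these numbers such that
\[
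\|\pi_s(g)-\pi_t(g)\|_2<\varepsilon\sqrt c/2,\qquad g\in F .
\]
Let $\Gamma$ act on $p_sL^2(\mathcal{N})p_t$ by
$\xi\mapsto\pi_s(g)\xi\pi_t(g)^*$. Taking $g=1$ above shows that the vector
$\xi_0=p_sp_t$ has norm at least $\sqrt c/2$. For $g\in F$,
\[
\|\pi_s(g)\xi_0-\xi_0\pi_t(g)\|_2=\|p_s(\pi_s(g)-\pi_t(g))p_t\|_2
<\varepsilon\|\xi_0\|_2 .
\]
Hence there is a nonzero invariant vector. The partial isometry $v\in\mathcal{N}$ in
its polar decomposition satisfies $\pi_s(g)v=v\pi_t(g)$ for all $g\in\Gamma$. Since
both relative commutants are trivial, $vv^*=p_s$ and $v^*v=p_t$. So $s=t$, a
contradiction.
\end{proof}

\begin{corollary}\label{negative}
There is a separable $II_1$ factor $\MM$ with property (T) such that no $M_n(\MM)$
is generated by a Kazhdan group of unitaries.
\end{corollary}

\begin{proof}
Let $\MM_0=L(SL_3(\mathbb{Z}))$. This factor has property (T) \cite{CJ}, and so do
all its amplifications \cite{PopaCorr}. Choose $t>0$ such that none of the numbers
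$nt$ lies in the countable set given by Theorem \ref{countable} for $\MM_0$, and let
$\MM=\MM_0^t$.
\end{proof}

\noindent\textbf{Remark.} By Theorem \ref{completion}, the factor in Corollary
\ref{negative} is not generated by any rigid $\ast$-subring of unitary type. In
other words, each $\ast$-subring of unitary type that generates it has a derivation
which is not approximately inner, although the factor has property (T). The same
theorem reduces the question left open in the introduction to one that does not
mention groups: does every property (T) factor have an amplification that is
generated by a rigid $\ast$-ring of unitary type?

\end{document}
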